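\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\pagestyle{myheadings}
\markboth{Contact Structures on Products with Surfaces}{Contact Structures on Products with Surfaces}

\title{Uniqueness and Fillability of Contact Structures\\
on Products with Surfaces of Higher Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the contact structures which Bourgeois constructed on $N\times\Sigma$,
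where $(N,\xi)$ is a closed contact manifold and $\Sigma$ a closed oriented
surface of genus $g$. For $g=1$ they depend on the choice of an open book, and
they need not be strongly fillable even if $\xi$ is Stein fillable. We show that
both phenomena disappear for $g\ge2$. All Bourgeois structures, and in fact all
second order deformations of $\xi\oplus T\Sigma$, lie in a single isotopy class
$\xi_\Sigma$. Every strong or Liouville filling $V$ of $\xi$ yields a filling of
$\xi_\Sigma$ of the same kind on $V\times\Sigma$. In particular, the product of a
Liouville domain with $\Sigma$ is again a Liouville domain. The proofs reduce
these statements to the inequality
$$\{a_1,b_1\}+\dots+\{a_g,b_g\}>0$$
for Poisson brackets, which we solve by a duality argument. We also prove that
$\xi_\Sigma$ is tight for all $g\ge2$ if and only if $N\times\R^2$ is tight.
\medskip

{\bf Math.\ Subject Classification}: 53D35, 53D10, 57R17
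\end{abstract}

\section*{Introduction}

Let $(N,\xi)$ be a closed cooriented contact manifold of dimension $2n-1$.
Starting from a supporting open book, whose existence is due to Giroux
\cite{Gi2} (see also \cite{HH}), Bourgeois \cite{B} found a contact form
$\alpha$ for $\xi$ and functions $f_1,f_2$ on $N$ such that
\begin{equation}\label{torus}
\alpha+f_1\,dx-f_2\,dy
\end{equation}
is a contact form on $N\times T^2$. Using the branched covering construction of
Geiges \cite{Ge2}, he went on to obtain contact structures on $N\times\Sigma$ for
every closed oriented surface $\Sigma$ of positive genus.

One would like to know what these structures depend on, and which properties of
$\xi$ they inherit. For the torus the answers are delicate. Bourgeois showed that
the result depends on the open book, cf.\ \cite{LMN}. Weak fillability is
inherited \cite{MNW,LMN}, and the structure is Stein fillable if the open book has
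a Weinstein page and trivial monodromy \cite{LMN}. Bowden, Gironella and Moreno
\cite{BGM}, however, found strong obstructions to strong fillability, which apply
also when $\xi$ is Stein fillable. All this is visible for $N=S^1$. There
$(f_1,f_2)=(\cos k\theta,\sin k\theta)$, $k\ge1$, gives the standard sequence of
tight structures on $T^3$, of which only the first is strongly fillable \cite{E}.
Tightness in genus one is treated in \cite{BGM,AZ}.

The closest work on higher genus is Gironella's \cite{G}. He proved that the
branched covering is well defined up to isotopy once the structure on
$N\times T^2$ and the covering map are fixed. He also showed that weak fillability
is inherited, and that the result is overtwisted if $\xi$ is overtwisted and the
genus is large. To our knowledge, it has remained open whether these structures
depend on the open book, and whether they inherit strong or Liouville fillability.
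We settle both questions in all dimensions and for every genus $g\ge2$. The answers
are the opposite of those for the torus.

It is convenient to work with a larger class of forms. Let $\alpha$ be any
contact form for $\xi$. Let $A_1$ and $A_2$ be $1$-forms on $\Sigma$ which depend
smoothly on a point of $N$, and regard them as forms on $N\times\Sigma$. We call
\begin{equation}\label{def}
\alpha_\eps=\alpha+\eps A_1+\eps^2A_2
\end{equation}
a {\em second order deformation} of $\xi\oplus T\Sigma$, if
$$\alpha_\eps\wedge(d\alpha_\eps)^n=\eps^2\,{\rm vol}+O(\eps^3)$$
for a positive volume form ${\rm vol}$ on $N\times\Sigma$. Then $\ker\alpha_\eps$
is a contact structure for small $\eps>0$. By Gray's theorem, its isotopy class
does not depend on $\eps$.

In Section 1 we show that this class is determined by a tuple of $2g$ functions
which satisfies one inequality, and that the Bourgeois structures arise in this way.
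Section 2 collects two tools, one from convexity and one from transversality.
In Section 3 we use them to prove

\begin{theorem}\label{t1}
Let $\Sigma$ have genus $g\ge2$. Then all second order deformations of
$\xi\oplus T\Sigma$ define the same isotopy class $\xi_\Sigma$ of contact
structures on $N\times\Sigma$. This class contains the Bourgeois structures for all
supporting open books and all branched coverings $\Sigma\to T^2$.

Moreover, if $\varphi$ is a coorientation preserving contactomorphism of $(N,\xi)$
and $h$ an orientation preserving diffeomorphism of $\Sigma$, then
$\varphi\times h$ is isotopic to a contactomorphism of $\xi_\Sigma$.
\end{theorem}

For $N=S^1$ the uniqueness also follows from Giroux's classification of contact
structures on circle bundles \cite{Gi1}. Our main result is proven in Section 4:

\begin{theorem}\label{t2}
Let $\Sigma$ have genus $g\ge2$, and let $V$ be a strong symplectic filling of
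$(N,\xi)$. Then $V\times\Sigma$ carries a symplectic form which makes it a strong
filling of $(N\times\Sigma,\xi_\Sigma)$. If $V$ is a Liouville filling, then so is
$V\times\Sigma$.
\end{theorem}

The symplectic form is of course not a product: it integrates to zero over
$\Sigma$. No Weinstein structure on $V$ is assumed, and $N$ need not be connected.
The theorem can therefore be iterated.

\begin{corollary}\label{cor}
Let $\Sigma,\Sigma_1,\dots,\Sigma_k$, $k\ge1$, be closed oriented surfaces of genus
at least two.
\begin{enumerate}[{\rm (i)}]
\item If $V$ is a Liouville domain of dimension $2n$ with $H_n(V;\R)\ne0$, then
$V\times\Sigma$ is a Liouville domain which is not homotopy equivalent to a
Weinstein domain of its dimension.
\item For every compact connected oriented surface $S$ with nonempty boundary,
$S\times\Sigma_1\times\dots\times\Sigma_k$ is a Liouville domain.
\item There is a contact structure on $S^1\times\Sigma_1\times\dots\times\Sigma_k$
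which has Liouville fillings of unbounded Euler characteristic. For $k\ge2$ it has no
Weinstein filling.
\end{enumerate}
\end{corollary}

Liouville domains with disconnected boundary, as in (ii), were first found by
McDuff \cite{M} in dimension four and by Geiges \cite{Ge1} in dimension six.
Massot, Niederkr\"uger and Wendl \cite{MNW} constructed them in all dimensions
from number fields. Many four-dimensional examples come from taut foliations
\cite{Ma}. The new point is that they can be obtained by a product construction
which applies to every Liouville domain.

In Section 5 we turn to tightness, in the sense of Borman, Eliashberg and
Murphy \cite{BEM}. We write $N\times\R^2$ for the contact manifold given by
$\alpha+\frac12(x\,dy-y\,dx)$.

\begin{theorem}\label{t3}
If $N\times\R^2$ is tight, then $\xi_\Sigma$ is tight for every genus $g\ge2$.
If $N\times\R^2$ is overtwisted, then $\xi_\Sigma$ is overtwisted for all
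sufficiently large $g$.
\end{theorem}

The second statement uses large neighborhoods in the manner of \cite{NP,CMP,G}.
It does not decide the case of small genus.

\section{Contact and Symplectic Forms on Products}

Throughout, $\Sigma$ is a closed connected oriented surface of genus $g\ge1$.
Contact manifolds are oriented by their contact forms, and products have the
product orientation.

\subsection{The Curvature}

Let $(W,\omega)$ be a symplectic manifold of dimension $2n$. We define the Poisson
bracket and the Hamiltonian vector fields by
$$\{a,b\}\,\omega^n=n\,da\wedge db\wedge\omega^{n-1},\qquad X_ab=\{a,b\}.$$
Then $[X_a,X_b]=X_{\{a,b\}}$, and $X_a$ preserves $\omega^n$.

By a {\em family} we mean a differential form on $\Sigma$ which depends smoothly on
a point of $W$. It is also a form on $W\times\Sigma$. Let $A$ be a family of
$1$-forms, given by $A=p\,dx+q\,dy$ in oriented local coordinates on $\Sigma$.
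We put
$$B(A)=\{p,q\}\,dx\wedge dy,\qquad F(A)=d_\Sigma A-B(A),$$
with the bracket taken in the variable on $W$. If $\pi^{kl}=\{w_k,w_l\}$ for
local coordinates $w_k$ on $W$, then
\begin{equation}\label{B}
B(A)=\tfrac12\sum_{k,l}\pi^{kl}\,\partial_kA\wedge\partial_lA .
\end{equation}
So $B(A)$ and $F(A)$ are well defined families of $2$-forms. The family $F(A)$ is
the curvature of a Hamiltonian connection, and the next lemma is the familiar fatness
criterion; for the contact case see Lerman \cite{L} and \cite{G}.

\begin{lemma}\label{curv}
On $W\times\Sigma$ we have $(\omega+dA)^{n+1}=(n+1)\,\omega^n\wedge F(A)$.
\end{lemma}

\begin{proof}
Write $dA=d_WA+d_\Sigma A$. Counting degrees along $W$ and along $\Sigma$, we find
$$(\omega+dA)^{n+1}=(n+1)\,\omega^n\wedge d_\Sigma A
+\tbinom{n+1}{2}\,\omega^{n-1}\wedge(d_WA)^2 .$$
Now use that $(d_WA)^2=-2\,d_Wp\wedge d_Wq\wedge dx\wedge dy$.
\end{proof}

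Consider in particular the symplectization $SN=(0,\infty)\times N$ with
$\omega=d(r\alpha)$. We identify $N$ with $\{r=1\}$. A function or a family on $SN$ is
{\em homogeneous} if it is $r$ times one which does not depend on $r$. The space $\cH$
of homogeneous functions does not depend on the choice of $\alpha$, and it is closed
under the bracket. For $a\in\cH$, the field $X_a$ is invariant under the dilations
$r\mapsto sr$. It thus projects to a vector field on $N$, and it is complete.

If $A$ is a family parametrized by $N$, then Lemma \ref{curv}, applied to $rA$, gives
\begin{equation}\label{cont}
(\alpha+A)\wedge\big(d(\alpha+A)\big)^n
=n\,\alpha\wedge(d\alpha)^{n-1}\wedge\frac{F(rA)}{r}.
\end{equation}

\subsection{Reduction to an Inequality for Poisson Brackets}

Since $B$ is quadratic,
\begin{equation}\label{exp}
F(\eps A_1+\eps^2A_2)=\eps\,d_\Sigma A_1
+\eps^2\big(d_\Sigma A_2-B(A_1)\big)+O(\eps^3).
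\end{equation}

\begin{definition}
A pair $(A_1,A_2)$ of families of $1$-forms is {\em admissible}, if
$d_\Sigma A_1=0$ and $d_\Sigma A_2-B(A_1)$ is a positive area form on $\Sigma$ for
every point of $W$. Its {\em class} is the map $c=[A_1]\colon W\to H^1(\Sigma;\R)$.
\end{definition}

By \eqref{cont} and \eqref{exp}, the form \eqref{def} is a second order deformation
if and only if $(rA_1,rA_2)$ is admissible on $SN$. Second order deformations thus
correspond to homogeneous admissible pairs. Replacing $\alpha$ by $e^f\alpha$ and $A_i$
by $e^fA_i$ does not change $\ker\alpha_\eps$, so the choice of $\alpha$ plays no role.

Fix a basis $u_1,v_1,\dots,u_g,v_g$ of $H^1(\Sigma;\R)$ with $u_j\cdot v_k=\delta_{jk}$
and $u_j\cdot u_k=v_j\cdot v_k=0$. For a smooth map $c\colon W\to H^1(\Sigma;\R)$
we write
$$c=\sum_{j=1}^g(a_ju_j-b_jv_j),\qquad P(c)=\sum_{j=1}^g\{a_j,b_j\},$$
and we call $c$ {\em positive} if $P(c)>0$ everywhere.

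\begin{lemma}\label{red}
\begin{enumerate}[{\rm (i)}]
\item The class of an admissible pair is positive.
\item Every positive $c$ is the class of an admissible pair. If $W$ has an end of the
form $[R,\infty)\times N\subset SN$ on which $c$ is homogeneous, or if $W=SN$ and $c$ is
homogeneous, then the pair can be chosen homogeneous there.
\item Two homogeneous admissible pairs on $SN$ define isotopic contact structures on
$N\times\Sigma$, provided their classes are joined by a piecewise smooth path of
positive homogeneous maps.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_\Sigma A_1=0$ and $c=[A_1]$. The forms $\partial_kA_1$ in \eqref{B} are
closed, with classes $\partial_kc$. Hence
\begin{equation}\label{int}
\int_\Sigma B(A_1)=\tfrac12\sum_{k,l}\pi^{kl}\,\partial_kc\cdot\partial_lc=-P(c).
\end{equation}
Together with Stokes' theorem this proves (i).

Choose a metric on $\Sigma$ whose area form $\sigma$ has integral $1$. Hodge theory
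provides a linear operator $G$ which assigns a primitive to each $2$-form of integral
zero and which takes smooth families to smooth families. By \eqref{int} we can define
$$A_2(A_1)=G\big(P(c)\,\sigma+B(A_1)\big).$$
Then $d_\Sigma A_2(A_1)-B(A_1)=P(c)\,\sigma$. So $(A_1,A_2(A_1))$ is admissible
whenever $c$ is positive, and it is homogeneous where $A_1$ is. Taking for $A_1$
the harmonic representative $H(c)$ of $c$, we obtain (ii).

For (iii), let $(A_1,A_2)$ and $(A_1',A_2')$ be the two pairs, and let $c_t$,
$0\le t\le1$, be the path. Put
$$A_1^t=H(c_t)+(1-t)\big(A_1-H(c_0)\big)+t\big(A_1'-H(c_1)\big).$$
The pairs $(A_1^t,A_2(A_1^t))$ are admissible. For a fixed first component, the set
of admissible second components is convex. We therefore get a path of homogeneous
admissible pairs between the given ones. By compactness, one small $\eps$ gives contact
forms along the whole path, and Gray's theorem applies.
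\end{proof}

\subsection{Bourgeois' Forms}\label{bourg}

According to \eqref{cont}, the form \eqref{torus} is a positive contact form exactly
when $\{rf_1,rf_2\}>0$. The theorem of Bourgeois \cite{B} therefore implies:
\begin{equation}\label{pair}
\text{For every closed $(N,\xi)$ there are $a,b\in\cH$ with $\{a,b\}>0$.}
\end{equation}
For $N=S^1$ one can take $a=r\cos\theta$ and $b=r\sin\theta$.

Write $a=rf_1$, $b=rf_2$ and $\{a,b\}=rm$, so that $m$ is a positive function on $N$. Let
$\theta_1,\theta_2$ be closed $1$-forms on $\Sigma$ with $\theta_1\wedge\theta_2\ge0$.
Let $\kappa$ be a $1$-form on $\Sigma$ such that $d\kappa>0$ at all zeros of
$\theta_1\wedge\theta_2$. For $\delta>0$ we consider
\begin{equation}\label{std}
\alpha_\eps=\alpha+\eps\,(f_1\theta_1-f_2\theta_2)+\eps^2\delta\,\kappa .
\end{equation}
The corresponding curvature is
\begin{equation}\label{stdF}
r\,\eps^2\big(m\,\theta_1\wedge\theta_2+\delta\,d\kappa+\eps\delta\,\Xi\big).
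\end{equation}
Here $\Xi$ is a combination of $\theta_1\wedge\kappa$ and $\theta_2\wedge\kappa$ whose
coefficients are functions on $N$, independent of $\eps$ and $\delta$. If $\delta$ is
small, then $m\,\theta_1\wedge\theta_2+\delta\,d\kappa>0$, and \eqref{std} is a second
order deformation.

Now let $\pi\colon\Sigma\to T^2$ be an orientation preserving branched covering.
Take $\theta_1=\pi^*dx$ and $\theta_2=\pi^*dy$. Let $\kappa$ be supported near the branch
points and equal to $\rho^2d\phi$ in polar coordinates close to each of them. The
{\em Bourgeois structure} on $N\times\Sigma$ is the kernel of \eqref{std} for $\eps=1$ and
small $\delta$; cf.\ \cite{B,Ge2,G}. The only zeros of $\theta_1\wedge\theta_2$ are the
branch points, and there $\theta_1$, $\theta_2$ and $\Xi$ vanish. So $d\kappa+\eps\,\Xi$ is
positive near these points for all $0\le\eps\le1$. For small $\delta$, the form \eqref{stdF}
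is then positive for all $0<\eps\le1$. We conclude:

\begin{lemma}\label{bourgeois}
Every Bourgeois structure on $N\times\Sigma$ is isotopic to the contact structure of a
second order deformation.
\end{lemma}

\section{Preliminaries on Duality and Transversality}

For fixed $a_1,\dots,a_g$, the inequality $\sum\{a_j,b_j\}>0$ is linear in the $b_j$.
We shall solve it by excluding the dual objects, which are invariant measures. This
method goes back to Sullivan \cite{S}.

\begin{lemma}\label{HB}
Let $K$ be a compact metrizable space, and let $L\subset C(K,\R)$ be a linear
subspace which contains no strictly positive function. Then there is a Borel
probability measure $\nu$ on $K$ with $\int f\,d\nu=0$ for all $f\in L$.
\end{lemma}

\begin{proof}
The strictly positive functions form an open convex cone disjoint from $L$. The
Hahn--Banach theorem gives a functional which vanishes on $L$ and is positive on
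this cone. After normalization it is a probability measure.
\end{proof}

Let $K$ be a compact subset of a manifold $M$, and let $l\ge0$. Then there is a finite
dimensional space $\cP\subset C_c^\infty(M)$ which realizes every $l$-jet at every point of
a neighborhood of $K$. Indeed, embed $M$ in a Euclidean space, and multiply the polynomials
of degree at most $l$ by a cut-off function. We shall choose perturbations in such spaces
by means of the following form of Sard's theorem.

\begin{lemma}\label{sard}
Let $E\to U$ be a vector bundle, and let $Z\subset E$ be a finite union of submanifolds,
each of codimension greater than $\dim U$. Let $\cP$ be a finite dimensional vector space
and $\Psi\colon U\times\cP\to E$ a smooth map such that each $\Psi(x,\cdot)$ is an affine
surjection onto $E_x$. Then $\Psi(U\times\{h\})\cap Z=\emptyset$ for almost all $h\in\cP$.
\end{lemma}

\begin{proof}
As $\Psi$ is a submersion, $\Psi^{-1}(Z)$ is a finite union of manifolds of dimension less
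than $\dim\cP$. Its projection to $\cP$ has measure zero.
\end{proof}

\section{Uniqueness}

In this section $g\ge2$ and $W=SN$. We give $\cH\cong C^\infty(N)$ the $C^1$-topology.

\begin{definition}
A tuple $(a_1,\dots,a_g)\in\cH^g$ is {\em good}, if there are $b_1,\dots,b_g\in\cH$ with
$\sum\{a_j,b_j\}>0$. A function $a\in\cH$ is {\em regular}, if $da$ has no zeros on $SN$.
\end{definition}

The good tuples form an open set. The function $rf$ is regular if and only if $0$ is a
regular value of $f$, so the regular functions are open and dense in $\cH$.

For $a\in\cH$, let $U_a\subset SN$ be the set of points at which $X_a$ is not a multiple of
$r\partial_r$. It is open and invariant under dilations. We say that $a'\in\cH$
{\em complements} $a$, if the differentials of the functions
$$a',\quad X_aa',\quad X_a^2a',\quad\dots$$
span $T^*_xSN$ for every $x\in U_a$.

\begin{lemma}\label{good}
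A tuple in $\cH^g$ is good if one of its entries is regular and is complemented by
another entry.
\end{lemma}

\begin{proof}
Denote the two entries by $a$ and $a'$, and assume that the tuple is not good. By
Lemma \ref{HB} there is a probability measure $\nu$ on $N$ with
\begin{equation}\label{nu}
\int_NX_ab\,d\nu=\int_NX_{a'}b\,d\nu=0\qquad\text{for all }b\in\cH .
\end{equation}
Let $\mu$ be the measure $r^{-2}dr\otimes\nu$ on $SN$. For $\beta\in C_c^\infty(SN)$ we put
$$\bar\beta(r,x)=\int_0^\infty\beta(sr,x)\,s^{-2}\,ds .$$
Then $\bar\beta\in\cH$ and $\int\beta\,d\mu=\int_N\bar\beta\,d\nu$. The map
$\beta\mapsto\bar\beta$ commutes with dilation invariant vector fields. Hence \eqref{nu} gives
\begin{equation}\label{mu}
\int X\beta\,d\mu=0\qquad\text{for all }\beta\in C_c^\infty(SN)
\end{equation}
for $X=X_a$ and $X=X_{a'}$. Property \eqref{mu} passes to commutators. It therefore holds for
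the Hamiltonian vector fields of all the functions $X_a^ka'$.

Write $\mu=u\,\omega^n$ with a distribution $u$. Since Hamiltonian vector fields preserve
$\omega^n$, equation \eqref{mu} says that $Xu=0$. The fields in question span the tangent
space at each point of $U_a$. So $u$ is a locally constant function on $U_a$; in particular it
is constant along the rays in $U_a$. On the other hand, the dilation by $s$ multiplies
$\mu$-measures by $s^{-1}$ and volumes by $s^n$. Thus $u=0$ on $U_a$.

It follows that $\nu$ is supported in the compact set $N\setminus U_a$. On this set
$X_a=\tau\,r\partial_r$ for a continuous function $\tau$, which has no zeros because $a$ is
regular. Now \eqref{nu} reads $\int\tau b\,d\nu=0$ for all $b\in C^\infty(N)$. This forces
$\nu=0$, a contradiction.
\end{proof}

The next lemma is a Hamiltonian, one-parameter version of the fact that a generic pair of
vector fields is bracket generating \cite{Lo}.

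\begin{lemma}\label{generic}
Let $a,a',a''\in\cH$. There are arbitrarily small $h\in\cH$ such that $(1-t)a'+ta''+h$
complements $a$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Let $\cP\subset\cH\cong C^\infty(N)$ be a finite dimensional space which realizes all
$(8n+1)$-jets on $N$. We first claim that, for $x\in U_a\cap N$, the linear map
\begin{equation}\label{jets}
\cP\to(T_x^*SN)^{4n+1},\qquad h\mapsto\big(d(X_a^{2j}h)(x)\big)_{j=0,\dots,4n}
\end{equation}
is surjective.

The projection of $X_a$ to $N$ does not vanish at $x$. So it equals $\partial_s$ in suitable
local coordinates $(s,y)$ on $N$. Solving a linear differential equation in $s$, we find
a positive homogeneous function $\rho$ near the ray through $x$ with $X_a\rho=0$. If we write
$h=\rho\,k(s,y)$, then $X_a^{2j}h=\rho\,\partial_s^{2j}k$. In the coordinates $(\rho,s,y)$, the
components of the differential of this function are
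$$\partial_s^{2j}k,\qquad\rho\,\partial_s^{2j+1}k,\qquad\rho\,\partial_{y_i}\partial_s^{2j}k .$$
For $j=0,\dots,4n$ these involve pairwise distinct derivatives of $k$, all of order at most
$8n+1$. This proves the claim.

The tuples of $4n+1$ covectors which do not span a space of dimension $2n$ form a finite union
of submanifolds, indexed by the rank, of codimension at least $2n+2$. The manifold
$U=(U_a\cap N)\times\R$ has dimension $2n$. We apply Lemma \ref{sard} to the map which evaluates
the expression in \eqref{jets} on $(1-t)a'+ta''+h$. For almost all $h\in\cP$, the spanning
condition then holds on $U$, and by homogeneity it holds on $U_a\times\R$.
\end{proof}

\begin{proposition}\label{conn}
For $g\ge2$, any two positive homogeneous maps $SN\to H^1(\Sigma;\R)$ are joined by a
piecewise linear path of such maps.
\end{proposition}

\begin{proof}
We first join any two good tuples $a=(a_j)$ and $a'=(a_j')$ through good tuples. By openness
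we may assume that $a_1$ and $a_2'$ are regular. Choose convex open neighborhoods of $a$ and
$a'$ which consist of good tuples. By Lemmas \ref{good} and \ref{generic} there is an
arbitrarily small $h$ such that
$$\big(a_1,\ (1-t)a_2+ta_2'+h,\ (1-t)a_3+ta_3',\ \dots\big)$$
is good for all $t$. We take $h$ so small that this path starts in the neighborhood of $a$,
that $a_2'+h$ is regular, and that $(a_1',a_2'+h,a_3',\dots)$ lies in the neighborhood of $a'$.
The path ends at the good tuple $a''=(a_1,a_2'+h,a_3',\dots)$.

Now we exchange the roles of the first two entries. For arbitrarily small $h'$, the tuples
$$\big((1-t)a_1+ta_1'+h',\ a_2'+h,\ a_3',\ \dots\big)$$
are good for all $t$. If $h'$ is small enough, this path starts in a convex neighborhood of
$a''$ consisting of good tuples, and it ends in the neighborhood of $a'$. So $a$ and $a'$ are
joined by a piecewise linear path of good tuples.

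Divide this path into finitely many pieces, on each of which a single tuple $(b_j)$ satisfies
$\sum\{a_j,b_j\}>0$. For a fixed tuple $(a_j)$, the solutions $(b_j)$ form a convex set. We can
thus interpolate linearly between the solutions at the division points, and between them and
the prescribed solutions at the two ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Second order deformations exist by Section \ref{bourg}. Their classes are positive by
Lemma \ref{red}(i). By Proposition \ref{conn} and Lemma \ref{red}(iii) they all define the same
isotopy class, and by Lemma \ref{bourgeois} this class contains the Bourgeois structures.

Finally, $(\varphi\times h)^*\alpha_\eps$ is a second order deformation for the contact form
$\varphi^*\alpha$. Hence, for small $\eps$, its kernel is isotopic to $\ker\alpha_\eps$.
Composing $\varphi\times h$ with this isotopy, we obtain a contactomorphism.
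\end{proof}

\begin{remark}
For the Bourgeois structures alone there is a shorter argument. Their classes have the form
$au-bv$ with $\{a,b\}>0$ and $u\cdot v>0$, and the pairs $(u,v)$ with $u\cdot v>0$ form a
connected set. So two such classes can be deformed to $c=au_1-bv_1$ and $c'=a'u_2-b'v_2$,
respectively. Then
$$P\big((1-t)c+tc'\big)=(1-t)^2\{a,b\}+t^2\{a',b'\}>0 .$$
This shows clearly why the second handle is needed.
\end{remark}

\section{Symplectic Fillings}

A {\em strong filling} of $(N,\xi)$ is a compact symplectic manifold $(V,\omega)$ without closed
components and with oriented boundary $N$, such that $\omega$ has a primitive near $N$ which
restricts to a contact form $\alpha$ for $\xi$. It is a {\em Liouville filling} if this primitive
is defined on all of $V$. We can treat the components separately and thus assume that $V$ is
connected. We denote by
$$W=V\cup\big([1,\infty)\times N\big)$$
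the completion of $V$, with $\omega=d(r\alpha)$ on the end $\{r\ge1\}$.

\begin{proposition}\label{ext}
There are $a_1,b_1,a_2,b_2\in C^\infty(W)$, homogeneous for large $r$, such that
$\{a_1,b_1\}+\{a_2,b_2\}>0$ on $W$.
\end{proposition}

We shall choose $a_1$ and $a_2$ so that their flows have no common finite invariant measure.
Lemma \ref{HB} will then provide $b_1$ and $b_2$.

Take $a,b\in\cH$ as in \eqref{pair}. Replacing $(a,b)$ by $(-a,-b)$ if necessary, we may assume
that $a$ is positive somewhere. Since $\{a,b\}>0$, the function $a$ has no critical points. We can
therefore extend $a|_{\{r\ge1\}}$ to a Morse function $a_1$ on $W$ with finitely many critical
points. It is unbounded above, and the vector field $X_1=X_{a_1}$ is complete.

\begin{lemma}\label{rec}
There is a compact set $K\subset W$ which contains the support of every finite Borel measure that
is invariant under the flow of $X_1$.
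\end{lemma}

\begin{proof}
By homogeneity there are constants $m_0,C>0$ such that
$$X_1b\ge m_0r\quad\text{and}\quad|X_1r|\le Cr\quad\text{on }\{r\ge1\},
\qquad|b|\le C\quad\text{on }\{r=1\}.$$
By Poincar\'e's theorem, almost every point is recurrent in both time directions. Let $x$ be such
a point with $r(x)>1$. As long as its orbit stays in the end, $b$ increases along it with speed at
least $m_0$. Recurrence thus implies that the orbit meets $\{r=1\}$ in both directions. Let
$t_-<0<t_+$ be the first such times. Integrating along the orbit, we get
$$r(x)-1\le C\int_{t_-}^{t_+}r\,dt\le\frac{C}{m_0}\int_{t_-}^{t_+}X_1b\,dt\le\frac{2C^2}{m_0}.$$
So we can take $K=V\cup\{1\le r\le1+2C^2/m_0\}$.
\end{proof}

\begin{lemma}\label{escape}
There is a function $a_2\in C_c^\infty(W)$ such that no nonempty compact subset of $K$ is invariant
under the flows of both $X_1$ and $X_2=X_{a_2}$.
\end{lemma}

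\begin{proof}
We first find $a_2$ with the following two properties:
\begin{enumerate}[(a)]
\item The $X_2$-orbit of each critical point $p$ of $a_1$ contains a point at which $a_1>a_1(p)$.
\item If $x\in K$ is not a critical point of $a_1$, then $X_1^ka_2(x)\ne0$ for some
$k\in\{1,\dots,2n+1\}$.
\end{enumerate}
Since $W$ is connected and $a_1$ is unbounded above, there are pairwise disjoint embedded arcs
$\gamma_p$ from the critical points $p$ to points where $a_1>a_1(p)$. Prolong them slightly at both
ends. The covector field $\omega(\dot\gamma_p,\cdot)$ along $\gamma_p$ annihilates $\dot\gamma_p$.
Hence it is the differential, along $\gamma_p$, of a function which vanishes on $\gamma_p$. With the
appropriate sign, this function has $\gamma_p$ as a Hamiltonian orbit. We cut these functions off in
disjoint neighborhoods of the arcs and add them. The sum satisfies (a), and so does every
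$C^2$-small perturbation of it.

Let $\cP\subset C_c^\infty(W)$ be a finite dimensional space which realizes all $(2n+1)$-jets on an
open neighborhood of $K$. Let $U$ be this neighborhood with the critical points of $a_1$ removed.
A flow box for $X_1$ shows that
$$\cP\to\R^{2n+1},\qquad h\mapsto\big(X_1h(x),\dots,X_1^{2n+1}h(x)\big)$$
is surjective for each $x\in U$. By Lemma \ref{sard}, with $Z$ the zero section, we achieve (b) by
adding a small element of $\cP$.

Now suppose that $K'\subset K$ is nonempty, compact and invariant under both flows. Let $x$ be a
point at which $a_1|_{K'}$ is maximal. By (a), $x$ is not a critical point of $a_1$. The function
$a_1$ is constant along the $X_1$-orbit of $x$. So each point $y$ of this orbit is again a maximum
point of $a_1|_{K'}$. As $K'$ contains the $X_2$-orbit of $y$, we conclude that
$$X_1a_2(y)=-X_2a_1(y)=0 .$$
Thus $X_1a_2$ vanishes along the whole $X_1$-orbit of $x$, in contradiction to (b).
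\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
Let $b_0$ and $w>0$ be smooth functions on $W$ which agree with $b$ and $r$, respectively, on the
end. We compactify $W$ to $\overline W$ by adding a copy $N_\infty$ of $N$ at $r=\infty$. The
functions
\begin{equation}\label{L}
\frac{\{a_1,\,tb_0+\beta_1\}+\{a_2,\beta_2\}}{w},
\qquad t\in\R,\quad\beta_1,\beta_2\in C_c^\infty(W),
\end{equation}
do not depend on $r$ for large $r$. They therefore form a linear subspace of $C(\overline W,\R)$. It
suffices to show that one of them is strictly positive, for then $b_1=tb_0+\beta_1$ and
$b_2=\beta_2$ are as required.

Otherwise Lemma \ref{HB} gives a probability measure $\nu$ on $\overline W$ which annihilates all the
functions \eqref{L}. Since $w$ is bounded below by a positive constant, $\mu=w^{-1}\nu|_W$ is a finite
measure on $W$. Taking $t=0$ we find
$$\int X_j\beta\,d\mu=0\qquad\text{for all }\beta\in C_c^\infty(W),\quad j=1,2 .$$
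Let $\phi_j^s$ be the flow of the complete vector field $X_j$. Then $\beta\circ\phi_j^s$ has compact
support, and
$$\frac{d}{ds}\int\beta\circ\phi_j^s\,d\mu=\int X_j(\beta\circ\phi_j^s)\,d\mu=0 .$$
So $\mu$, and with it its support, is invariant under both flows. By Lemma \ref{rec} the support is a
compact subset of $K$, and by Lemma \ref{escape} it is empty.

Hence $\nu$ is concentrated on $N_\infty$. But for $t=1$ and $\beta_1=\beta_2=0$, the function
\eqref{L} equals $\{a,b\}/r>0$ on $N_\infty$. Its integral is positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Since $g\ge2$, Proposition \ref{ext} gives a positive map
$$c=a_1u_1-b_1v_1+a_2u_2-b_2v_2\colon W\to H^1(\Sigma;\R).$$
It is homogeneous on $\{r\ge R\}$ for some $R\ge1$. By Lemma \ref{red}(ii), it is the class of an
admissible pair $(A_1,A_2)$ which is homogeneous there. The domain $V'=V\cup\{1\le r\le R+1\}$ is
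compact and diffeomorphic to $V$. By Lemma \ref{curv} and \eqref{exp},
$$\Omega=\omega+d(\eps A_1+\eps^2A_2)$$
is a symplectic form on $V'\times\Sigma$ for small $\eps>0$.

On $\{r\ge R\}\times\Sigma$ we have $\Omega=d(r\alpha_\eps)$, where
$$\alpha_\eps=\alpha+\eps\,r^{-1}A_1+\eps^2\,r^{-1}A_2$$
is a second order deformation of $\xi\oplus T\Sigma$. By Theorem \ref{t1}, $\ker\alpha_\eps$ represents
$\xi_\Sigma$. So $(V'\times\Sigma,\Omega)$ is a strong filling of $\xi_\Sigma$.

If $V$ is a Liouville filling, then $r\alpha$ extends to a primitive $\lambda$ of $\omega$ on $W$. In
this case $\lambda+\eps A_1+\eps^2A_2$ is a primitive of $\Omega$ on $V'\times\Sigma$, and it equals
$r\alpha_\eps$ near the boundary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A Weinstein domain of dimension $2l$ has a handle decomposition with handles of index at most $l$.
In (i) we have $l=n+1$, whereas $H_{n+2}(V\times\Sigma;\R)\ne0$. This proves (i). Every surface $S$ as
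in (ii) is a Liouville domain, so (ii) follows by applying Theorem \ref{t2} $k$ times.

For (iii) we take surfaces $S$ with one boundary component. By Theorems \ref{t1} and \ref{t2}, the
contact structure induced on $Y=S^1\times\Sigma_1\times\dots\times\Sigma_k$ does not depend on $S$, up
to isotopy. The Euler characteristics $\chi(S)\prod\chi(\Sigma_i)$ are unbounded.

The last claim is an instance of the topological obstruction in \cite{BCS}. Let $k\ge2$, and suppose
that $Y$ bounds a Weinstein domain $M$. Then $M$ is built from $Y$ with handles of index at least
$k+1\ge3$, so $\pi_1(Y)\to\pi_1(M)$ is an isomorphism. As $Y$ is aspherical, the inclusion $Y\to M$ has a
left homotopy inverse. This is impossible, since the fundamental class of $Y$ vanishes in $M$.
\end{proof}

\section{Tightness}

A contact manifold is overtwisted if it contains an overtwisted disc \cite{BEM}, and tight otherwise. We
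only need that such a disc is compact and has a simply connected neighborhood. In particular, it lifts to
every covering. We denote by $D_\rho\subset\R^2$ the closed round disc of radius $\rho$.

\begin{lemma}\label{disc}
Let $\beta$ be a $1$-form on a closed disc $D$ with $d\beta>0$ and $\int_Dd\beta=\pi\rho^2$. Then
$(N\times D,\alpha+\beta)$ is contactomorphic to $N\times D_\rho\subset N\times\R^2$.
\end{lemma}

\begin{proof}
Moser's theorem gives an area preserving diffeomorphism $\psi\colon D_\rho\to D$. Then
$\psi^*\beta=\frac12(x\,dy-y\,dx)+dh$ for a function $h$. If $\Phi^t$ is the Reeb flow of $\alpha$, the map
$(w,z)\mapsto(\Phi^{-h(z)}w,\psi(z))$ pulls $\alpha+\beta$ back to $\alpha+\frac12(x\,dy-y\,dx)$.
\end{proof}

Theorem \ref{t1} allows us to represent $\xi_\Sigma$ by a form which is particularly simple over an
annulus. Choose a smooth map $\Sigma\to T^2$ of degree one with nonnegative Jacobian which collapses the
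complement of one handle to a point. Let $\theta_1$ and $\theta_2$ be the pull-backs of $dx$ and $dy$. Since
$g\ge2$, the collapsed part contains an annulus
$$T=[-1,1]_p\times(\R/\Z)_q$$
with nonseparating core $\{p=0\}$, oriented by $dp\wedge dq$. Let $D$ be a closed disc on which
$\theta_1\wedge\theta_2>0$.

On $\Sigma'=\Sigma\setminus\operatorname{int}D$ we choose an area form which equals $dp\wedge dq$ on $T$. It has
a primitive $\kappa$. The restriction $H^1(\Sigma';\R)\to H^1(T;\R)$ is onto, so we can add a closed form to
$\kappa$ and achieve that $\kappa=p\,dq$ on $T$. Finally we extend $\kappa$ over $D$.

With these data and a small $\delta$, the form \eqref{std} is a second order deformation. We fix $\eps_0>0$
such that it is a contact form for $0<\eps\le\eps_0$. Over $T$ it equals
$$\alpha_\eps=\alpha+\eps^2\delta\,p\,dq .$$

\begin{proof}[Proof of Theorem \ref{t3}]
Assume first that $N\times\R^2$ is overtwisted. Then so is the interior of $N\times D_\rho$ for some $\rho$.
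Carry out the above construction for genus two. Consider the $k$-fold cyclic covering
$\widetilde\Sigma\to\Sigma$ given by a homomorphism $\pi_1(\Sigma)\to\Z/k$ which sends the core of $T$ to a
generator. The surface $\widetilde\Sigma$ has genus $k+1$. The pull-back of $\alpha_\eps$ is again a second order
deformation, and it is a contact form for $0<\eps\le\eps_0$. So the pull-back of $\alpha_{\eps_0}$ represents
$\xi_{\widetilde\Sigma}$.

Over the preimage of $T$, which is a single annulus, this form equals $\alpha+\eps_0^2\delta\,p\,dq$ with
$q\in\R/k\Z$. The annulus has area $2k\eps_0^2\delta$. For all large $k$ it contains a disc of area $\pi\rho^2$.
By Lemma \ref{disc}, $\xi_{\widetilde\Sigma}$ is then overtwisted.

Conversely, assume that $\xi_\Sigma$ is overtwisted for some $g\ge2$. We have to show that $N\times\R^2$ is
overtwisted. Cut $\Sigma$ along the core of $T$, and glue copies of the resulting surface in a row to obtain an
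infinite cyclic covering. An overtwisted disc for $\alpha_{\eps_0}$ lifts to this covering. The lift lies over
the interior of a finite chain of copies.

The chain has two boundary circles, both given by $p=0$. We attach to them the half-cylinders $\{p\ge0\}$ and
$\{p\le0\}$, respectively, and call the resulting open surface $S$. On these cylinders we extend $\theta_1$ and
$\theta_2$ by zero and $\kappa$ by $p\,dq$. Formula \eqref{std} then defines contact forms $\alpha_\eps$ on
$N\times S$ for $0<\eps\le\eps_0$, and $\alpha_{\eps_0}$ is overtwisted.

Let $S_1\subset S$ be the compact surface obtained by truncating the two cylinders at $|p|=1$. By Stokes'
theorem, $\int_{S_1}d\kappa=2$. So there is a positive area form on $S$ which agrees with $d\kappa$ outside a compact
subset of $\operatorname{int}S_1$ and has the same integral over $S_1$. Its difference from $d\kappa$ has a compactly
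supported primitive. Hence we find a form $\kappa'$ on $S$ with $d\kappa'>0$ and $\kappa'=\kappa$ outside a compact set.
Consider
$$\alpha_{\eps,t}=\alpha+\eps t\,(f_1\theta_1-f_2\theta_2)
+\eps^2\delta\big(t^2\kappa+(1-t^2)\kappa'\big),\qquad0\le t\le1 .$$
The coefficient of $r\eps^2$ in its curvature is
$$t^2\big(m\,\theta_1\wedge\theta_2+\delta\,d\kappa\big)+(1-t^2)\,\delta\,d\kappa'>0 ,$$
and the terms of higher order have compact support. So there is an $\eps_1\in(0,\eps_0]$ such that
$\alpha_{\eps_1,t}$ is a contact form for all $t$.

We now decrease $\eps$ from $\eps_0$ to $\eps_1$, and then $t$ from $1$ to $0$. This gives a path of contact forms
on $N\times S$. Outside a fixed compact set they have the form $\alpha+C(s)\,p\,dq$ with positive constants $C(s)$.
There the vector field in the proof of Gray's theorem is $-(\dot C/C)\,p\,\partial_p$. Its flow thus exists for the
whole path, and the two ends of the path are contactomorphic. It follows that
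$$\big(N\times S,\ \alpha+\beta\big),\qquad\beta=\eps_1^2\delta\,\kappa',$$
is overtwisted.

The universal covering $\widetilde S$ of $S$ is a plane, and $d\beta>0$. An overtwisted disc lifts to
$N\times\widetilde S$, where it lies over the interior of a closed disc. By Lemma \ref{disc}, $N\times\R^2$ is
overtwisted.
\end{proof}

\end{document}
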